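\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{klemma}{Key-Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\mathbb{C}[[\hbar]]}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\f}{\mathfrak}
\newcommand{\g}{\mathfrak{g}}

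\title{Elementary functions in deformation quantization\\ and the Etingof--Kazhdan $R$-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $r$ be a solution of the classical Yang--Baxter equation on a finite-dimensional vector space $V$. Given a Drinfeld associator, the Etingof--Kazhdan construction turns $r$ into a quantum $R$-matrix, whose entries are formal series in $\hbar$. We prove that, for every $r$ and every associator, a change of basis makes these series algebraic functions of $\hbar$ and of finitely many exponentials $e^{\lambda\hbar}$. It follows that the Etingof--Kazhdan quantum group of every finite-dimensional Lie bialgebra has a form over a field of such functions. The same holds for the Koszul dual deformations of $S(V^*)$ and $\Lambda(V)$ attached to an $r$-matrix of Hecke type.
\end{abstract}

\section*{Introduction}
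The known universal quantization formulas are infinite series built from a Drinfeld associator. We prove that the Etingof--Kazhdan series, evaluated on any finite-dimensional input, sums to elementary functions after a change of basis. We first state the result and then describe the proof.

\subsection{}
Shoikhet proved in [Sh] that Tamarkin's quantizations of $S(V^*)$ and $\Lambda(V)$ by a quadratic Poisson bivector are Koszul dual over $\Ch$. As he points out, the transcendental ingredient of Tamarkin's theory is the Etingof--Kazhdan quantization [EK1]. It depends on an associator $\Phi$, and on the universal level this dependence is essential [T]. The coefficients of the Knizhnik--Zamolodchikov associator are multiple zeta values, and a general associator need not even converge.

The quantum groups and quadratic algebras met in practice are much simpler. Their relations involve only $\hbar$ and a few parameters $q=e^{\lambda\hbar}$. One would like to know whether this is special to those examples, or a property of the universal construction itself.

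\subsection{}
Put
\[
k=\C((\hbar)),\qquad \FF=\C\bigl(\hbar,\ e^{\lambda\hbar}:\lambda\in\C\bigr)\subset k,\qquad \OO=\FF\cap\Ch .
\]
Then $\OO$ is a discrete valuation ring with completion $\Ch$. We call a series in $\Ch$ \emph{trigonometric} if it lies in $\OO$, and \emph{elementary} if it is algebraic over $\FF$.

Let $V$ be a finite-dimensional complex vector space, and let $r\in\End(V)^{\otimes2}$ satisfy
\[
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0 .
\]
The left tensor factors of $r$ span a Lie subalgebra of $\End(V)$, and so do the right ones. Answering a question of Drinfeld [D3], Etingof and Kazhdan attach to $r$ and $\Phi$ a solution $R=1+\hbar r+\dots$ of the quantum Yang--Baxter equation. We recall it in Section 1.2.

\begin{theorem}
For every $r$ and every associator $\Phi$ there is $g\in1+\hbar\End(V)[[\hbar]]$ such that all entries of $(g\otimes g)R(g\otimes g)^{-1}$ are elementary. If one of the two Lie algebras spanned by the tensor factors of $r$ is solvable, the entries can be made trigonometric.
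\end{theorem}

Thus every $\GL(V)$-invariant polynomial in the entries of $R$ is an elementary function of $\hbar$. In particular it converges near $0$, even when $\Phi$ diverges.

\begin{remark}
The Theorem also describes the dependence on $r$. Let $Z$ be an irreducible variety of solutions. The algebraic closure of $\C(Z)$ is isomorphic to $\C$ as a field, so the Theorem applies to the generic point of $Z$. Up to conjugation, the quantization map $r\mapsto R$ is therefore generically algebraic in $r$, $\hbar$ and finitely many $e^{\hbar\lambda_i(r)}$, where the $\lambda_i$ are algebraic functions on $Z$.
\end{remark}

\subsection{}
We give two applications in Section 6. The first extends the Drinfeld--Jimbo form of a quantum group to all finite-dimensional Lie bialgebras $\g_+$. The Etingof--Kazhdan algebra $U_\hbar(\g_+)$ is the completion of a lattice in a finitely generated Hopf algebra over a finite extension of some field $\C(\hbar,e^{\lambda_1\hbar},\dots,e^{\lambda_m\hbar})$.

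The second returns to Koszul duality. An $r$-matrix of Hecke type, for example any skew-symmetric one, defines a quadratic Poisson bivector. Its $R$-matrix gives Koszul dual deformations of $S(V^*)$ and $\Lambda(V)$, and their relations are elementary.

\subsection{}
The closest earlier results concern two opposite classes of Lie algebras. For the standard $r$-matrix of a semisimple or Kac--Moody algebra, the Etingof--Kazhdan quantization is the Drinfeld--Jimbo one [EK6]. For all Belavin--Drinfeld $r$-matrices, Etingof, Schedler and Schiffmann found explicit quantizations [ESS]. On the other side, for skew-symmetric $r$ satisfying a nilpotency condition the universal series terminates on each representation; see Etingof--Gelaki [EG] and Gelaki [G]. In general there is neither a classification nor a reason for the series to terminate.

The existence of \emph{some} quantization of $r$ that is algebraic in $\hbar$ follows from [EK1] by Artin approximation. That argument says nothing about the functorial quantization, which is our subject.

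We use several known ideas. The braided functors attached to coisotropic subalgebras are taken from \v{S}evera [Se]; compare also [AT]. Section 2.3 follows the pattern of Delorme's classification of Lagrangian subalgebras in reductive Lie algebras [De]. Lemma 3.2 is a variant of the triviality of symmetric invariant twists, for which see [D1], [NT].

\subsection{}
Here is the plan of the proof. The Etingof--Kazhdan twist $J$ is a product of $V$-valued formal functions on a group $G$. These functions are invariant under a Lagrangian subalgebra $\f l$. The associator acts on formal functions by differential operators of infinite order, and this makes the series hard to sum.

On polynomial functions the associator acts through finite-dimensional modules. There we can control it: it is described by quantum groups on the simple ideals, and it is a polynomial in $\hbar$ on the complementary ideal. But there are too few $\f l$-invariant polynomial functions.

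We therefore replace $\f l$ by its largest ideal $\f n$ spanned by nilpotent elements. There are enough $\f n$-invariant polynomial functions, and their product is trigonometric in suitable bases. The main computation shows that this product equals $J$ composed with the exponential of a constant operator.

This controls $J$ on the vectors fixed by a certain finite group $\Gamma_0$. To pass to all vectors, we apply to $J$ an arbitrary derivation of the field $k$ over $\FF$. The result is a Hochschild cocycle, and a Galois argument shows that it is a coboundary. Algebraic functions enter only at this step.

\subsection{}
We leave two questions open. We do not know whether the entries can always be made trigonometric. We also prove nothing about quadratic Poisson bivectors that do not come from an $r$-matrix. Tamarkin's theory applies the Etingof--Kazhdan functor to an infinite-dimensional graded bialgebra, where our arguments fail, and the Sklyanin algebras suggest that elliptic functions are needed there.

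\subsection{}
The sections are arranged as follows.

Section 1 recalls the twist $J$ and writes it in terms of functions on $G$.

Section 2 contains the Lie theory, in particular the structure of $\f n$.

Section 3 shows that the product of $\f n$-invariant polynomial functions is trigonometric.

Section 4 compares this product with $J$ and proves the Key-Lemma.

Section 5 deduces the Main Theorem, and Section 6 gives the applications.

\section{The Etingof--Kazhdan twist}

\subsection{Drinfeld categories}
Fix an associator $\Phi(x,y)$ over $\C$ in the sense of [D2]. It is the exponential of a Lie series without linear terms. Hence $\Phi(x,y)=1$ if $x,y$ commute, and
\begin{equation}\label{prod}
\Phi(x+x',y+y')=\Phi(x,y)\Phi(x',y')
\end{equation}
if $x,y$ commute with $x',y'$.

A Lie algebra is \emph{quadratic} if it has a non-degenerate invariant symmetric form $\langle\,,\rangle$. Let $t$ be the inverse tensor. The modules over such a Lie algebra, with morphisms extended to $\Ch$, form the braided \emph{Drinfeld category}. Its associativity constraint is $\Phi(\hbar t_{12},\hbar t_{23})$ and its braiding is $\beta=\sigma e^{\hbar t/2}$, where $\sigma$ is the flip. When the Lie algebra is Zariski dense in a connected algebraic group $K$, we write $\CC(K)$ for the subcategory of finite-dimensional rational $K$-modules.

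Let $P$ be a commutative algebra on which the Lie algebra acts by derivations, and suppose that its product $\mu$ satisfies $\mu t=0$. Then $P$ is a commutative algebra in the Drinfeld category as well. The functor $V\mapsto P\otimes V$ is lax monoidal, with the product
\begin{equation}\label{star}
f*g=(\mu\otimes1\otimes1)(1\otimes\beta^{-1}\otimes1)(f\otimes g),\qquad f\in P\otimes V,\quad g\in P\otimes W .
\end{equation}
The associativity constraints are suppressed in this formula.

\subsection{The twist and the $R$-matrix}
Let $\g=\g_+\oplus\g_-$ be a finite-dimensional Manin triple, and let $r\in\g_+\otimes\g_-$ be its canonical element. By [EK1, \S5], every matrix solution as in Section 0.2 is the image of such an $r$ in a representation $V$ of $\g$. The two Lie algebras of Section 0.2 are then identified with $\g_\pm$.

We use the functorial form of the construction ([EK1, Part II], recalled in [EK6, \S4.1]). Let $M_+=U(\g)/U(\g)\g_+$. Its dual $M_+^*$ is an algebra as in Section 1.1. Evaluation at $1$ identifies $(M_+^*\otimes V)^{\g_-}$ with $V$; write $\tilde v$ for the invariant element with value $v$. Define $J_{V,W}\in\End(V\otimes W)[[\hbar]]$ by
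\begin{equation}\label{J}
\tilde v*\tilde w=\bigl(J_{V,W}(v\otimes w)\bigr)^{\sim}.
\end{equation}
Then $J=1+\hbar r/2+\dots$ is a monoidal structure on the forgetful functor $V\mapsto V[[\hbar]]$. The $R$-matrix on $V$ is given by
\[
\sigma R=J_{V,V}^{-1}\,\beta\,J_{V,V}.
\]

\subsection{Functions on the group}
Write $\g=\f s_0\oplus\f e_0$, where $\f s_0$ is the sum of the simple non-abelian ideals and $\f e_0$ is its orthogonal complement. Let $S_0$ be the simply connected group of $\f s_0$. By Ado's theorem, the given module $V$ is a summand of a faithful finite-dimensional module. Let $G_1$ be the algebraic hull of $\f e_0$ in that module, and put $G=S_0\times G_1$. Then $V$ is a rational $G$-module and $\g$ is Zariski dense in $G$. The inclusion $\g\subset\Lie G$ may be strict.

Consider $\f d=\g\oplus\g$ with the form $\langle\,,\rangle\oplus(-\langle\,,\rangle)$, and the group $D=G\times G$. The diagonal $\f a$ and the subalgebra
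\[
\f l=\g_-\oplus\g_+
\]
are complementary Lagrangian subalgebras of $\f d$. We put $\f s=\f s_0\oplus\f s_0$, $\f e=\f e_0\oplus\f e_0$ and $S=S_0\times S_0$. Every $G$-module is regarded as a $D$-module through the first factor. From now on $V,W$ denote arbitrary finite-dimensional rational $G$-modules.

The group $D$ acts on $G$ by left and right translations, and the stabilizer of $1$ is the diagonal subgroup $A$. Put
\[
P=\C[G],\qquad \widehat P=\bigl(U(\f d)/U(\f d)\f a\bigr)^*=U(\g)^* .
\]
Since $\g$ is dense, $P$ embeds into $\widehat P$. Since $\f a$ is Lagrangian, $\mu t=0$ on both algebras, where $t$ now refers to $\f d$. So we have the product (\ref{star}) for $\f d$.

The invariants of $0\oplus\g_+$ in $\widehat P$ form the algebra $M_+^*$. Hence
\[
(\widehat P\otimes V)^{\f l}=(M_+^*\otimes V)^{\g_-}.
\]
The second copy of $\g$ acts trivially on $V$ and $W$. By (\ref{prod}) it contributes nothing to the constraints occurring in (\ref{star}). Therefore (\ref{J}) holds for the product $*$ of $\f d$, which is the only one we use below.

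\section{The structure of a Lagrangian subalgebra}

\subsection{Quadratic Lie algebras without simple ideals}
\begin{lemma}
Let $\f e$ be a quadratic Lie algebra without simple non-abelian ideals, and let $\f r$ be its radical.
\begin{itemize}
\item[(1)] The ideal $\f r^\perp$ is abelian.
\item[(2)] On any tensor product of three finite-dimensional $\f e$-modules, $\Phi(\hbar t_{12},\hbar t_{23})$ is a polynomial in $\hbar$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\f i=[\f e,\f r]$. By invariance of the form, $\f c=\f i^\perp$ is the centralizer of $\f r$. It is a semisimple $\f e$-module, hence a direct sum of minimal ideals. These are abelian by assumption, so $\f c$ is abelian. As $\f r^\perp\subset\f c$, this proves (1).

We have $\f c=Z\oplus[\f e,\f c]$, where $Z$ is the center of $\f e$. The subspace $[\f e,\f c]$ lies in $\f i$, so it is orthogonal to $\f c$. Choose a maximal non-degenerate subspace of $Z$, and let $t^0$ be the inverse of the form on it. Then $t'=t-t^0$ pairs to zero with $\f c\otimes\f c$, that is, $t'\in\f i\otimes\f e+\f e\otimes\f i$.

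The ideal $\f i$ acts by zero on every simple finite-dimensional module. So $t'_{12}$ and $t'_{23}$ strictly lower the tensor product of composition filtrations. Since $t^0$ is central, $\Phi(\hbar t_{12},\hbar t_{23})=\Phi(\hbar t'_{12},\hbar t'_{23})$, and the latter series terminates.
\end{proof}

\subsection{The ideal $\f n$}
Let $L\subset D$ be the algebraic hull of $\f l$. By Chevalley's theorem, $\Lie[L,L]=[\f l,\f l]$. Define
\[
\f n=\{x\in\f l:\ d\chi(x)=0\text{ for all characters }\chi\text{ of }L\}.
\]
The group $L/[L,L]$ is the product of a torus and a vector group, and $\f n/[\f l,\f l]$ lies in the Lie algebra of the vector group. Hence $\f n=\Lie N$ for a closed connected subgroup $N\supset[L,L]$ whose radical is unipotent. In particular $N$ has no non-trivial characters, and $\f n$ is spanned by nilpotent elements of $\Lie D$. Put
\[
Q=L/N,\qquad E=\f l/\f n\subset\Lie Q,\qquad \f z=\f n^\perp\cap\f a .
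\]
The group $Q$ is commutative. The form puts $E$ and $\f z$ in duality; fix dual bases $\{e_i\}$ and $\{z_i\}$.

\begin{lemma}
We have $[\f z,\f l]\subset\f n$ and $[\f z,\f z]=0$. Thus the abelian Lie algebra $E\oplus\f z$ acts on $X^{\f n}$ for every $\f d$-module $X$. On $X^{\f n}\otimes Y^{\f n}$ one has
\begin{equation}\label{t}
t=\sum_i(e_i\otimes z_i+z_i\otimes e_i).
\end{equation}
\end{lemma}
\begin{proof}
Since $\langle[\f z,\f l],\f l\rangle=\langle\f z,[\f l,\f l]\rangle=0$, the space $\f z$ normalizes $\f l$. The identity component of the normalizer of $\f l$ in $D$ normalizes $L$ and fixes its characters. Therefore $[\f z,\f l]\subset\f n$. Then $\langle[\f z,\f z],\f l\rangle=\langle\f z,[\f z,\f l]\rangle=0$, so $[\f z,\f z]\subset\f l\cap\f a=0$.

To get (\ref{t}), write $t$ using a basis of $\f l$ that extends a basis of $\f n$, and the dual basis of $\f a$.
\end{proof}

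\subsection{The ideal $\f n$ splits}
\begin{proposition}
We have $\f n=(\f n\cap\f s)\oplus(\f n\cap\f e)$. There is a parabolic subalgebra $\f m\oplus\f u\subset\f s$, with Levi part $\f m$ and nilradical $\f u$, such that $\f n\cap\f s=\f h\oplus\f u$ with $\f h\subset[\f m,\f m]$. Moreover, $[\f m,\f m]$ is a direct sum of two copies of a semisimple quadratic Lie algebra, with opposite forms, and $\f h$ is the diagonal.
\end{proposition}
\begin{proof}
Let $\f p,\f p'$ be the projections of $\f l$ to $\f s$ and $\f e$, and put $\f k=\f l\cap\f s$, $\f k'=\f l\cap\f e$. As $\f l$ is Lagrangian, $\f k=\f p^\perp$ in $\f s$ and $\f k'=\f p'^\perp$ in $\f e$. The Lie algebras $\f p/\f k$ and $\f p'/\f k'$ are both isomorphic to $\f l/(\f k\oplus\f k')$.

Choose a parabolic subalgebra $\f m\oplus\f u$ minimal among those containing $\f p$; it may be $\f s$ itself. Its orthogonal complement is $\f u$, so $\f u\subset\f k$. Let $\f h$ be the projection of $\f p\cap\f m$ to $\f m'=[\f m,\f m]$. By minimality, $\f h$ lies in no proper parabolic subalgebra of $\f m'$. Its algebraic hull then has trivial unipotent radical, by the Borel--Tits theorem, and no central torus. So $\f h$ is semisimple, and
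\[
\f p=\f h\oplus\f c_0\oplus\f u
\]
with $\f c_0$ central in $\f m$. In particular $\f p/\f k$ is reductive.

We claim that it is abelian. The images of $\f r\cap\f p'$ and $\f r^\perp\cap\f p'$ in the quadratic Lie algebra $\f p'/\f k'$ are orthogonal complements of each other. Both are solvable ideals, by Lemma 2.1(1). Since $\f p'/\f k'$ is reductive, the first is central, so the second contains the derived algebra. The derived algebra is thus semisimple and solvable, hence zero.

It follows that $\f h\subset\f k=\f p^\perp\subset\f p$. So $\f h$ is Lagrangian in $\f m'$, and $\f m'\cong\f h\oplus\f h$ as an $\f h$-module. For a simple ideal $\f h_j$ of $\f h$, let $\f m_j\cong\f h_j\otimes\C^2$ be the corresponding isotypic component. Comparing $\f h$-types shows that the $\f m_j$ are commuting ideals of $\f m'$. The adjoint module occurs once in $\Lambda^2\f h_j$. Hence, as a Lie algebra, $\f m_j$ is the tensor product of $\f h_j$ with a two-dimensional commutative unital algebra. This algebra is $\C\times\C$ because $\f m_j$ is semisimple. So $\f h_j$ is the diagonal in $\f m_j=\f h_j\oplus\f h_j$. The two forms are opposite because $\f h_j$ is isotropic.

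Finally, $\f h\oplus\f u$ lies in $\f l$ and is spanned by nilpotent elements, so it lies in $\f n$. A nilpotent element of $\f n$ projects to a nilpotent element of $\f p$, and these belong to $\f h\oplus\f u$. Thus the projection of $\f n$ to $\f s$ equals $\f n\cap\f s=\f h\oplus\f u$, which gives the splitting.
\end{proof}

\section{Trigonometric forms of Drinfeld categories}

\subsection{Quantum groups over $\OO$}
Let $K$ be a connected reductive group with quadratic Lie algebra, with fixed Chevalley generators. The parameters of its Drinfeld--Jimbo quantum group have the form $e^{c\hbar}$, and the non-zero quantum integers are units in $\OO$. So its highest weight modules $V_\lambda$ and their $R$-matrices are defined over $\OO$; see [L]. The finite direct sums of the $V_\lambda$, for dominant weights $\lambda$ of $K$, form a braided $\OO$-linear category $\QQ(K)$. Its reduction modulo $\hbar$ is the category of $K$-modules.

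We use Drinfeld's theorem ([D1], [D2]; see also [EK6, Theorems 3.7 and 4.2]): \emph{there is a braided equivalence $\QQ(K)\otimes_\OO\Ch\to\CC(K)$ which is the identity modulo $\hbar$.}

\begin{definition}
A lax monoidal functor $\CC(K)\to\CC(K')$ is \emph{trigonometric} if, under these equivalences, it is isomorphic to the extension of scalars of a lax monoidal functor $\QQ(K)\to\QQ(K')$. Trigonometric algebras in $\CC(K)$ are defined in the same way; infinite direct sums are allowed.
\end{definition}

\subsection{Rigidity}
Let $\CC^+\subset\CC(K)$ be a full subcategory containing the unit and closed under sums, summands and tensor products. Suppose that it contains a character $\delta$ such that every $K$-module lies in $\CC^+$ after tensoring with a power of $\delta$.

\begin{lemma}
A braided autoequivalence of $\CC^+$ which is the identity modulo $\hbar$ is monoidally isomorphic to the identity.
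\end{lemma}
\begin{proof}
We may assume that the underlying functor is the identity, with monoidal structure $1+\hbar^mc+\dots$, $m\ge1$. Let $C^+\subset\C[K]$ be the algebra of matrix coefficients of objects of $\CC^+$. Regard $c$ as a bilinear form on $C^+$. Compatibility with the constraints says that $c$ is a symmetric Hochschild cocycle with values in $\C$, where $C^+$ acts on $\C$ by evaluation at $1$.

So $c$ defines a commutative square-zero extension of $C^+$ by $\C$. Since $\delta(1)=1$, this extension is pulled back from $C^+[\delta^{-1}]=\C[K]$. The latter algebra is smooth, so the extension splits. Thus $c$ is the coboundary of a linear form $a$ on $C^+$.

Averaging over conjugation by $K$, we make $a$ invariant. Then $1+\hbar^ma$ is an automorphism of the identity functor, and it or its inverse removes the term $\hbar^mc$. We conclude by induction on $m$.
\end{proof}

Taking $\CC^+=\CC(K)$, we see that Definition 3.1 does not depend on the choice of the equivalences. Hence compositions and external products of trigonometric functors are trigonometric.

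\subsection{Diagonal invariants}
Let $K$ be semisimple, and let $\overline K$ be the same group with the opposite form.

\begin{lemma}
The functor of invariants of the diagonal subgroup on $\CC(K\times\overline K)$, with its obvious lax monoidal structure, is trigonometric. So is the algebra $\C[K]$ in $\CC(K\times\overline K)$.
\end{lemma}
\begin{proof}
The map sending an operator to minus its transpose is a Lie algebra homomorphism, and it sends $-t$ to $t$. So $Y\mapsto Y^*$, with the obvious identification $(Y\otimes Y')^*=Y^*\otimes Y'^*$, is a braided equivalence from $\CC(\overline K)$ to the opposite category of $\CC(K)$. Here ``opposite'' reverses the arrows and keeps the order of tensor factors.

There is a similar equivalence over $\OO$ from $\QQ(\overline K)$ to the opposite of $\QQ(K)$. It is induced by the anti-isomorphism $U_{q^{-1}}\to U_q$ which changes the signs of all Chevalley generators, including those of the Cartan subalgebra. This map preserves the coproduct and sends the $R$-matrix to the inverse $R$-matrix. By Lemma 3.2, the two equivalences correspond to each other.

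Both objects in the Lemma are expressed through the tensor product and this duality alone. The functor is $X\boxtimes Y\mapsto\Hom(Y^*,X)$, and its lax structure is the tensor product of morphisms. The algebra is the coend of the objects $Y^*\boxtimes Y$, and its product takes the coefficients of $Y$ and $Y'$ to those of $Y\otimes Y'$. Hence both are defined over $\OO$.
\end{proof}

\subsection{Parabolic invariants}
\begin{lemma}
The lax monoidal functor $X\mapsto X^{\f n\cap\f s}$ on $\CC(S)$ is trigonometric. Its value on a simple module has rank at most one.
\end{lemma}
\begin{proof}
We use the notation of Proposition 2.3. Conjugation in $S$ does not change the functor up to isomorphism. So we may assume that the parabolic subalgebra is standard, and that the isomorphism with graph $\f h$ preserves Chevalley generators. Let $M$ be the Levi subgroup and $M'$ its derived group.

Consider first $p(X)=X^{\f u}$. On $X^{\f u}\otimes Y^{\f u}$ the tensor $t$ of $\f s$ acts as the tensor $t$ of $\f m$. So $p\colon\CC(S)\to\CC(M)$ is a braided lax monoidal functor. It sends $V_\lambda$ to the simple $M$-module of highest weight $\lambda$. Hence it is fully faithful, and its image $\CC^+$ consists of the modules whose highest weights are dominant for $S$. The lax structure identifies $p(V_\lambda)\otimes p(V_\nu)$ with the summand of $p(V_\lambda\otimes V_\nu)$ on which the center of $\f m$ acts by $\lambda+\nu$. So $\CC^+$ is as in Section 3.2, with $\delta$ the sum of the fundamental weights that are characters of $M$.

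The quantum functor $p_q\colon\QQ(S)\to\QQ(M)$ sends $V_\lambda$ to the $U_q(\f m)$-submodule generated by its highest vector. It has the same properties; denote its image by $\QQ^+$. It is braided because the terms of the $R$-matrix whose weights lie outside the root lattice of $\f m$ vanish on these submodules.

Through $p_q$ and $p$, Drinfeld's equivalence for $S$ induces an equivalence $\QQ^+\otimes_\OO\Ch\to\CC^+$. The monoidal structure restricts to the summands just described. So the induced equivalence is braided monoidal and intertwines the lax structures of $p_q$ and $p$. By Lemma 3.2 it is isomorphic to the restriction of Drinfeld's equivalence for $M$. Thus $p$ is trigonometric.

Restriction from $M$ to $M'$ is a trigonometric monoidal functor. Indeed, the center does not contribute to the associativity constraint, and we may take Drinfeld's equivalence for $M$ to be the one induced from $M'$. Taking $\f h$-invariants is trigonometric by Lemma 3.3. The composition of these three functors is the one in the statement. The bound on the rank follows from Schur's lemma.
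\end{proof}

\subsection{The functor $\GG$}
For a $G$-module $V$ put
\[
\GG(V)=(P\otimes V)^{\f n}.
\]
The product $*$ is $\f d$-linear and $P$ is locally finite. So $*$ maps $\GG(V)\otimes\GG(W)$ to $\GG(V\otimes W)\otimes\Ch$, where the last tensor product is not completed.

An \emph{invariant twist} is a natural family of $G$-linear automorphisms $T_{V,W}\equiv1\bmod\hbar$ of $(V\otimes W)[[\hbar]]$, equal to $1$ if $V$ or $W$ is the unit object. It defines new constraints by
\[
\Phi^T\,T_{U\otimes V,W}(T_{U,V}\otimes1)=T_{U,V\otimes W}(1\otimes T_{V,W})\,\Phi,\qquad \beta^TT=T\beta .
\]
Then $(\mathrm{Id},T)$ is a braided equivalence from the new category to $\CC(G)$.

\begin{proposition}
There are an invariant twist $T$ and $D$-linear automorphisms $\gamma_V$ of $P\otimes V\otimes\Ch$, natural in $V$, with the following properties.
\begin{itemize}
\item[(1)] The matrices $\Phi^T$ and $\beta^T$ have entries in $\OO$.
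\item[(2)] The $\OO$-modules $\GG_\OO(V)=\gamma_V(\GG(V)\otimes\OO)$ satisfy $1\in\GG_\OO(\C)$ and
\[
T_{V,W}\bigl(\GG_\OO(V)*\GG_\OO(W)\bigr)\subset\GG_\OO(V\otimes W).
\]
\end{itemize}
\end{proposition}
\begin{proof}
Lift bases of the tensor product multiplicity spaces from $\C$ to $\OO$. This identifies $\QQ(S)$ with the category of $S$-modules, with morphisms extended to $\OO$, the usual tensor product, and constraints with entries in $\OO$. Drinfeld's equivalence becomes an invariant twist $T$ for $S$. We choose it to be a product of twists for the two factors $S_0$.

The twist $T$ acts on all $D$-modules. By (\ref{prod}), the constraints of $\CC(D)$ are the products of those for $\f s$ and for $\f e$. The associativity constraint for $\f e$ is polynomial by Lemma 2.1(2). The braiding for $\f e$ is trigonometric, since $e^{\hbar x}$ is trigonometric for any constant matrix $x$. So the twisted category of $D$-modules is defined over $\OO$. This gives (1).

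In the twisted category, the functor $\GG$ with the product $T\circ*$ is isomorphic, by means of $T_{P,V}$, to the composition of $V\mapsto P\otimes V$ and $X\mapsto X^{\f n}$. We treat these two functors in turn.

We have $P=\C[S_0]\otimes\C[G_1]$. By Lemma 3.3, the product of $P$ in the twisted category is defined over $\OO$ after a $D$-linear automorphism of $P\otimes\Ch$. Formula (\ref{star}) then defines the lax structure of the first functor over $\OO$.

By Lemma 3.4, the lax structure of $X\mapsto X^{\f n\cap\f s}$ is defined over $\OO$ after a natural automorphism of this functor. By the bound on the rank, the automorphism is given by a scalar on each $S$-isotypic component of $X$. So it extends to a $D$-linear automorphism of $X\otimes\Ch$. All these maps commute with $\f e$. By the splitting in Proposition 2.3, the same statement therefore holds for $X^{\f n}$.

Composing the three $D$-linear automorphisms gives $\gamma_V$.
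\end{proof}

\section{The main computation}

\subsection{The product of $\f n$-invariant functions}
Since $\f d=\f l\oplus\f a$, the map $f\mapsto(x\mapsto(xf)(1))$ identifies $\widehat P\otimes V$ with $\Hom(U(\f l),V)$. It identifies $(\widehat P\otimes V)^{\f n}$ with the space $\widehat B\otimes V$ of formal $V$-valued functions on $E$, where $\widehat B=S(E)^*$. The elements of $E$ act by partial derivatives, and $\tilde v$ is the constant function $v$. The elements of $\f z$ fix the point $1\in G$ and commute with $E$, so they act only on the values.

Define an operator $u_V\equiv1\bmod\hbar$ on $(\widehat B\otimes V)[[\hbar]]$ by
\[
u_V(b\otimes v)=b*\tilde v .
\]
It is natural in $V$, commutes with $E\oplus\f z$, and $u_\C=1$. Let $m$ denote the pointwise tensor product of functions.

\begin{proposition}
For $f\in\widehat B\otimes V$ and $g\in\widehat B\otimes W$ we have
\begin{equation}\label{main}
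u_{V\otimes W}^{-1}(u_Vf*u_Wg)=J_{V,W}\;m\,\exp\Bigl(-\frac\hbar2\sum_iz_i\otimes e_i\Bigr)(f\otimes g).
\end{equation}
\end{proposition}
\begin{proof}
By (\ref{t}), the operators $t_{12}$ and $t_{23}$ commute on a tensor product of three spaces of $\f n$-invariants. So $\Phi$ acts there trivially. Consequently, on $\f n$-invariants, $(f_1*f_2)*f_3=f_1*(f_2*f_3)$ whenever one of the three functions is scalar. On scalar functions $*$ is the usual product.

Let $b$ be scalar. The hexagon identity and the commutativity $\mu\beta^{-1}=\mu$ show that $f*b$ is the $*$-product of $\beta^{-1}(f\otimes b)$. Since $\f z$ kills $b$, formula (\ref{t}) gives
\[
\tilde v*b=\sum_{n\ge0}\frac{(-\hbar/2)^n}{n!}\sum_{i_1,\dots,i_n}(e_{i_1}\cdots e_{i_n}b)*(z_{i_1}\cdots z_{i_n}v)^{\sim}.
\]
Substitute this into $(b'*\tilde v)*(b*\tilde w)=b'*((\tilde v*b)*\tilde w)$ and use (\ref{J}). The result is (\ref{main}).
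\end{proof}

\subsection{The open orbit}
Put
\[
\Gamma=L\cap A,\qquad\Gamma_0=N\cap A,\qquad H=L/N\Gamma .
\]
The group $\Gamma_0$ is finite, because $\g_+\cap\g_-=0$. The group $H$ is a quotient of $Q$, so it is the product of a torus and a vector group.

The group $\Gamma$ preserves $\f a$, $\f l$, $\f n$ and $t$, and it acts trivially on $E$. So it acts on $\widehat B\otimes V$ through the values and preserves $*$. In particular it commutes with $J$ and with $u_V$.

Let $\GG^\circ(V)$ be the space of regular maps $\varphi\colon Q\to V$ with $\varphi(\gamma q)=\gamma\varphi(q)$ for all $\gamma\in\Gamma$. Such maps take values in $V^{\Gamma_0}$. They are the sections of a homogeneous vector bundle on $H$ with fiber $V^{\Gamma_0}$, and $\GG^\circ(\C)=\C[H]$. Since $E$ is dense in $Q$, Taylor expansion along $E$ embeds $\GG^\circ(V)$ into $\widehat B\otimes V$.

\begin{lemma}
\begin{itemize}
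\item[(1)] There is a character $b_0$ of $H$, lying in $\GG(\C)$, such that $\GG^\circ(V)=\GG(V)[b_0^{-1}]$ for all $V$.
\item[(2)] The operator $u_V$ restricts to an automorphism of $\GG^\circ(V)\otimes\Ch$ commuting with $Q$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) A polynomial function that vanishes on the orbit $G^\circ=L\cdot1\cong L/\Gamma$ has zero image in $\widehat P$, so it is zero. Hence $G^\circ$ is open in $G$.

The Picard group of $G$ is finite. So the divisorial part of $G\setminus G^\circ$ is the zero set of some $b_0\in P$ with $b_0(1)=1$, and $\C[G^\circ]=P[b_0^{-1}]$ by normality. The divisor of $b_0$ is invariant under the connected group $L$. Hence $b_0$ is an eigenvector of $L$, by Rosenlicht's lemma on units. It is $N$-invariant because $N$ has no characters.

Therefore $\GG(V)[b_0^{-1}]=(\C[G^\circ]\otimes V)^N$. The formula $\varphi(l)=(lf)(1)$ identifies this space with $\GG^\circ(V)$, and turns $b_0$ into a character of $H$.

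(2) Consider the coefficient of $\hbar^j$ in $u_V$. It commutes with $E$, and the value at $0$ of its action on a function depends only on a finite jet of the function. So it is a differential operator with constant coefficients. These coefficients lie in $\End_\Gamma(V)$. Such operators commute with $Q$. They preserve $\GG^\circ(V)\cap(Y\otimes V)$ for every finite-dimensional translation-invariant subspace $Y\subset\C[Q]$. These finite-dimensional spaces exhaust $\GG^\circ(V)$, and (2) follows.
\end{proof}

\subsection{Lattices}
Let $X$ be a finite-dimensional vector space. A \emph{lattice} in $X[[\hbar]]$ is the $\OO$-span of a $\Ch$-basis. Put $J^T=TJ$, with $T$ as in Proposition 3.5.

\begin{klemma}
There are lattices $V_\OO\subset V^{\Gamma_0}[[\hbar]]$, preserved by all maps of $G$-modules, such that
\[
J^T_{V,W}(V_\OO\otimes W_\OO)\subset(V\otimes W)_\OO .
\]
\end{klemma}
\begin{proof}
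Put $\LL(V)=u_V^{-1}\GG_\OO(V)\subset\GG^\circ(V)\otimes\Ch$. The map $u_V^{-1}\gamma_V$ identifies $\GG(V)\otimes\OO$ with $\LL(V)$ and commutes with $Q$ and $\f z$. The operator $\sum z_i\otimes e_i$ is locally finite on $\GG(V)\otimes\GG(W)$ and does not depend on $\hbar$. So the exponential in (\ref{main}) is an automorphism of $\LL(V)\otimes_\OO\LL(W)$. The operator $u_{V\otimes W}$ commutes with $T_{V,W}$ by naturality. Propositions 3.5 and 4.1 now give
\begin{equation}\label{incl}
J^T_{V,W}\,m\bigl(\LL(V)\otimes\LL(W)\bigr)\subset\LL(V\otimes W).
\end{equation}
In particular, for the pointwise product, $\LL(\C)$ is an $\OO$-algebra and $\LL(V)$ is a module over it. We shall obtain $V_\OO$ by evaluating $\LL(V)$ at a suitable point.

The eigenspaces of $Q$ in $\C[H]$ are one-dimensional. So $b_1=\gamma_\C b_0\in\LL(\C)$ is a multiple of $b_0$ by a unit of $\Ch$. Put $\LL^\circ(V)=\LL(V)[b_1^{-1}]$. We claim that
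\begin{equation}\label{form}
\LL^\circ(V)\otimes_\OO\Ch=\GG^\circ(V)\otimes\Ch .
\end{equation}
For $V=\C$ this is Lemma 4.2(1). In general, the left side is a $\C[H]$-submodule of the right side. Choose a finite-dimensional $Q$-stable subspace $Y\subset\GG(V)$ whose values at $1$ span $V^{\Gamma_0}$. Since $u_V\equiv1\bmod\hbar$, the values of $u_V^{-1}Y[[\hbar]]$ at $1$ span $V^{\Gamma_0}[[\hbar]]$. This space of sections is $Q$-stable, so it generates the bundle everywhere. This proves (\ref{form}).

The algebra $\LL^\circ(\C)$ is stable under the coaction of $H$. By (\ref{form}), its spectrum becomes $H$ after the faithfully flat base change $\OO\to\Ch$. So $\Spec\LL^\circ(\C)$ is an $H$-torsor over $\OO$. It is trivial, because $\OO$ is local and $H$ is a product of multiplicative and additive groups. An $\OO$-point of the torsor gives a point $h\in H(\Ch)$ at which all functions in $\LL^\circ(\C)$ take values in $\OO$. Since $Q\to H$ is smooth and surjective, $h$ lifts to $q\in Q(\Ch)$. Set
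\[
V_\OO=\{f(q):f\in\LL(V)\}=\{f(q):f\in\LL^\circ(V)\}.
\]
The two sets agree because $b_1(h)$ is a unit of $\OO$.

The module $V_\OO$ is the image of $\LL^\circ(V)\otimes_{\LL^\circ(\C)}\OO$, where the tensor product is taken at $h$. By (\ref{form}), extending scalars to $\Ch$ turns this tensor product into the fiber of the bundle at $h$. Evaluation at $q$ identifies the fiber with $V^{\Gamma_0}[[\hbar]]$. By faithful flatness, $V_\OO$ is a lattice. It is natural in $V$, and the required inclusion is (\ref{incl}) evaluated at $q$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The statement for Manin triples}
By Section 1.2, Theorem 0.2 follows from the next statement.

\begin{theorem}{\bf (Main Theorem)}
Let $(\g,\g_+,\g_-)$ be a finite-dimensional Manin triple, let $V$ be a finite-dimensional $\g$-module, and let $\Phi$ be any associator. Then the $R$-matrix on $V$ is conjugate under $1+\hbar\End(V)[[\hbar]]$ to a matrix with elementary entries. If $\Gamma_0$ is trivial, in particular if $\g_+$ or $\g_-$ is solvable, the entries can be made trigonometric.
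\end{theorem}

We begin with the second assertion. Note that
\begin{equation}\label{R}
\sigma R=(J^T)^{-1}\beta^TJ^T .
\end{equation}
Suppose $\Gamma_0=1$. Then $V_\OO$ is a lattice in $V[[\hbar]]$. The operator $J^T$ is invertible over $\Ch$, so by the Key-Lemma it maps $V_\OO\otimes V_\OO$ onto $(V\otimes V)_\OO$. The operator $\beta^T$ is an $\OO$-linear combination of maps of $G$-modules, so it preserves $(V\otimes V)_\OO$. Thus $R$ has entries in $\OO$ in any basis of $V_\OO$. We may choose this basis to reduce to a given basis of $V$.

If $\g_+$ or $\g_-$ is solvable, the projection of $N$ to the corresponding factor of $D$ is unipotent. The finite group $\Gamma_0$ lies in the diagonal, so it embeds into this projection. Hence it is trivial.

\subsection{Removing the finite group}
Let $\partial$ be any derivation of the field $k$ that vanishes on $\FF$. It is not assumed to be continuous. It acts on vectors and matrices entry by entry.

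\begin{proposition}
There is $a\in\End(V)\otimes k$ such that $\partial R=[a\otimes1+1\otimes a,R]$.
\end{proposition}
\begin{proof}
Let $\HH$ be the Hopf algebra over $k$ reconstructed from the rigid category $\CC(G)$ and its fiber functor. As a coalgebra it is $\C[G]\otimes k$. The product of matrix coefficients $[\xi,v]$, with $\xi\in V^*$ and $v\in V$, is
\[
[\xi,v]\cdot[\eta,w]=\bigl[(\xi\otimes\eta)(J^T)^{-1},\,J^T(v\otimes w)\bigr].
\]
Linear forms on $\HH$ are the same as natural families $a_V\in\End(V)\otimes k$, and similarly for bilinear forms. In the Hochschild complex of $\HH$ with trivial coefficients $k$, the coboundary of $a$ is, up to sign,
\[
(da)_{V,W}=(J^T)^{-1}a_{V\otimes W}J^T-a_V\otimes1-1\otimes a_W .
\]

Put $c=(J^T)^{-1}\partial J^T$. We have
\[
\Phi^TJ^T_{U\otimes V,W}(J^T_{U,V}\otimes1)=J^T_{U,V\otimes W}(1\otimes J^T_{V,W}),
\]
and $\partial\Phi^T=0$ by Proposition 3.5(1). The logarithmic derivative of this identity says that $c$ is a Hochschild $2$-cocycle. We show that its class in $\Ext^2_\HH(k,k)$ vanishes.

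The group $\Gamma_0$ commutes with $J^T$. So restriction to $\Gamma_0$ is a surjective Hopf algebra map from $\HH$ to the algebra $k^{\Gamma_0}$ of functions on $\Gamma_0$. The coefficients $[\xi,v]$ with $v\in V^{\Gamma_0}$ span the subalgebra $\HH_0$ of coinvariants.

Let $a^0_V$ be the $k$-linear operator on $V^{\Gamma_0}\otimes k$ that agrees with $\partial$ on $V_\OO$. It is well defined because $\partial$ kills $\OO$. Extend it by zero on the other $\Gamma_0$-isotypic components. This gives a natural family $a^0$. For $v\in V_\OO$ and $w\in W_\OO$, the Key-Lemma gives
\[
a^0J^T(v\otimes w)=\partial\bigl(J^T(v\otimes w)\bigr)=(\partial J^T)(v\otimes w)+J^T(a^0v\otimes w+v\otimes a^0w).
\]
So $c=da^0$ on $\HH_0\otimes\HH_0$, and the class of $c$ restricts to zero in $\Ext^2_{\HH_0}(k,k)$.

It remains to see that this restriction map is injective. Since $\HH$ has an antipode, the map
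\[
\HH\otimes_{\HH_0}\HH\to\HH\otimes k^{\Gamma_0},\qquad x\otimes y\mapsto\sum xy_{(1)}\otimes y_{(2)}|_{\Gamma_0},
\]
is surjective. For a coaction of a finite-dimensional Hopf algebra, the theorem of Kreimer and Takeuchi [KT] says that this map is then bijective, and that $\HH$ is projective over $\HH_0$ on both sides. Hence $\HH\otimes_{\HH_0}k\cong k^{\Gamma_0}$ is a direct sum of one-dimensional $\HH$-modules, and
\[
\Ext^2_{\HH_0}(k,k)=\Ext^2_\HH(\HH\otimes_{\HH_0}k,\,k).
\]
The restriction map is induced by the surjection $\HH\otimes_{\HH_0}k\to k$. This surjection splits, so the restriction map is injective.

Thus $c=da$ for some natural family $a$. Since $\partial\beta^T=0$, formula (\ref{R}) gives $\partial(\sigma R)=[\sigma R,c_{V,V}]$. By naturality $a_{V\otimes V}$ commutes with $\beta^T$, so the first term of $da$ commutes with $\sigma R$. The other two terms give the formula of the Proposition.
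\end{proof}

\subsection{A lemma on orbits, and the end of the proof}
\begin{lemma}
Let $X$ be a finite-dimensional rational representation of $\GL(V)$, and let $x\in X\otimes k$. Suppose that $\partial x$ is tangent to the orbit of $x$ for every derivation $\partial$ of $k$ over $\FF$. Then $gx$ has coordinates algebraic over $\FF$ for some $g\in1+\hbar\End(V)[[\hbar]]$.
\end{lemma}
\begin{proof}
Let $y$ be a generic matrix over $k$, and let $Z$ be the Zariski closure over $\FF$ of the point $yx$. It is $\GL(V)$-stable and contains the orbit of $x$. In characteristic zero, $Z$ is smooth at its generic point $yx$. Its tangent space there is spanned by the derivatives of $yx$ under the derivations of $k(y)$ over $\FF$. By assumption these derivatives are tangent to the orbit.

Translating by $y^{-1}$, we see that $Z$ is smooth at $x$ and that the orbit map $\GL(V)\to Z$ over $k$ is a submersion at $1$. By the implicit function theorem over the complete field $k$, the image of $1+\hbar\End(V)[[\hbar]]$ contains an $\hbar$-adic neighborhood of $x$ in $Z(k)$.

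Choose a projection from $Z$ to an affine space, defined over $\FF$ and \'etale at $x$. It is a local homeomorphism on $k$-points near $x$. Since $\FF$ is dense in $k$, there are points of $Z(k)$ arbitrarily close to $x$ whose projections have coordinates in $\FF$. Such points are algebraic over $\FF$.
\end{proof}

Apply the Lemma to $x=R$, using Proposition 5.2. This proves the first assertion of Theorem 5.1, and completes its proof.\qed

\section{Quantum groups and Koszul duality}

\subsection{Forms of quantum groups}
\begin{corollary}
Let $\g_+$ be a finite-dimensional Lie bialgebra, and let $U_\hbar$ be its Etingof--Kazhdan quantization. There are a finite extension $\KK\subset k$ of a field $\C(\hbar,e^{\lambda_1\hbar},\dots,e^{\lambda_m\hbar})$ and a finitely generated Hopf $\KK$-subalgebra $U_\KK\subset U_\hbar[\hbar^{-1}]$, whose coproduct takes values in the algebraic tensor product, such that:
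\begin{itemize}
\item[(1)] the map $U_\KK\otimes_\KK k\to U_\hbar[\hbar^{-1}]$ is injective;
\item[(2)] $U_\hbar$ is the $\hbar$-adic completion of $U_\KK\cap U_\hbar$.
\end{itemize}
\end{corollary}
\begin{proof}
Let $V$ be a faithful module over the double of $\g_+$. Choose a basis of $V[[\hbar]]$ as in Theorem 5.1, and a field $\KK$ of the stated type containing the entries of $R$.

By [EK6, Theorem 4.1], the functor of Section 1.2 lifts to a braided monoidal functor to Drinfeld--Yetter modules over $U_\hbar$. The coaction on $V[[\hbar]]$ is a matrix $(\ell_{ij})$ over $U_\hbar$ with $\Delta\ell_{ij}=\sum_s\ell_{is}\otimes\ell_{sj}$. Its entries act on $V[[\hbar]]$ by the blocks of the $R$-matrix. Since $V$ is faithful, the elements $\hbar^{-1}(\ell_{ij}-\delta_{ij})$ span $\g_+$ modulo $\hbar$.

Let $U_\KK$ be the $\KK$-algebra generated by the $\ell_{ij}$ and their images under all powers of the antipode $\mathsf S$. It is a Hopf subalgebra. The matrices $(\mathsf S^n\ell_{ij})$ are obtained from one another by inversion and transposition. So $U_\KK$ acts on all tensor powers of $V$ by matrices over $\KK$. The algebra $U(\g_+)$ acts faithfully on the sum of these tensor powers, hence so does $U_\hbar$. This proves (1).

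In a rigid braided category every object is isomorphic to its double dual. So the $\mathsf S^2\ell_{ij}$ lie in the $k$-span of the $\ell_{ij}$, and by (1) in their $\KK$-span. Thus the $\ell_{ij}$ and $\mathsf S\ell_{ij}$ generate $U_\KK$.

Finally, the reduction of $U_\KK\cap U_\hbar$ modulo $\hbar$ embeds into $U(\g_+)$ and contains $\g_+$. So it equals $U(\g_+)$, which gives (2).
\end{proof}

\subsection{Koszul dual quadratic algebras}
Let $r\in\End(V^*)^{\otimes2}$ be a solution of the classical Yang--Baxter equation of \emph{Hecke type}. This means that $r+r_{21}$ is a linear combination of $1$ and $\sigma$. Define a quadratic bivector $\alpha$ on $V$ by letting $\{x,y\}$, for $x,y\in V^*$, be the image of $\frac12(r-r_{21})(x\otimes y)$ in $S^2(V^*)$.

The operator $\sigma R$ is conjugate to $\beta$, which acts by scalars on $S^2(V^*)$ and on $\Lambda^2(V^*)$. Let $I\subset(V^*\otimes V^*)[[\hbar]]$ be the eigenspace of $\sigma R$ whose eigenvalue is $-1$ modulo $\hbar$. Let $I^\perp\subset(V\otimes V)[[\hbar]]$ be its annihilator.

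\begin{corollary}
The quadratic $\Ch$-algebra with relations $I$ is a deformation quantization of $S(V^*)$ by $\alpha$. It is Koszul. Its Koszul dual, with relations $I^\perp$, is a flat deformation of $\Lambda(V)$. In suitable dual bases the relations of both algebras have elementary coefficients.
\end{corollary}
\begin{proof}
The image of $t$ in $\End(V^*)^{\otimes2}$ is $\GL(V)$-invariant. So the multiplication $S^a\otimes S^b\otimes S^c\to S^{a+b+c}$ turns $t_{12}$ and $t_{23}$ into scalars, and $\Phi$ into $1$. Hence $S(V^*)$ is an algebra in the Drinfeld category. Composing its product with $J=1+\hbar r/2+\dots$ gives an associative graded deformation with Poisson bracket $\alpha$. Its relations in degree two are $J^{-1}(\Lambda^2V^*[[\hbar]])=I$.

In each internal degree $j$, the bar complex of this algebra is a finite complex of finite free $\Ch$-modules. Its reduction modulo $\hbar$ has homology only in degree $j$, of dimension $\dim\Lambda^j(V)$. The complex itself therefore has homology only in degree $j$, and this homology is free of the same rank. So the algebra is quadratic and Koszul over $\Ch$ in the sense of [Sh, \S1], and its dual is a flat deformation of $\Lambda(V)$.

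The projector onto $I$ is a linear polynomial in $\sigma R$ with coefficients in $\OO$. The last assertion now follows from Theorem 5.1.
\end{proof}

\begin{thebibliography}{EK6}
\bibitem[AT]{AT} A. Appel, V. Toledano Laredo, A 2-categorical extension of Etingof--Kazhdan quantisation, arXiv:1610.09744.
\bibitem[De]{De} P. Delorme, Classification des triples de Manin pour les alg\`ebres de Lie r\'eductives complexes, J. Algebra 246 (2001).
\bibitem[D1]{D1} V. Drinfeld, Quasi-Hopf algebras, Leningrad Math. J. 1 (1990), 1419--1457.
\bibitem[D2]{D2} V. Drinfeld, On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, Leningrad Math. J. 2 (1991), 829--860.
\bibitem[D3]{D3} V. Drinfeld, On some unsolved problems in quantum group theory, Lecture Notes in Math. 1510 (1992), 1--8.
\bibitem[EG]{EG} P. Etingof, S. Gelaki, On cotriangular Hopf algebras, Amer. J. Math. 123 (2001).
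\bibitem[EK1]{EK1} P. Etingof, D. Kazhdan, Quantization of Lie bialgebras, I, Selecta Math. 2 (1996), 1--41.
\bibitem[EK6]{EK6} P. Etingof, D. Kazhdan, Quantization of Lie bialgebras, part VI: quantization of generalized Kac--Moody algebras, arXiv:math/0004042.
\bibitem[ESS]{ESS} P. Etingof, T. Schedler, O. Schiffmann, Explicit quantization of dynamical $r$-matrices for finite dimensional semisimple Lie algebras, J. Amer. Math. Soc. 13 (2000).
\bibitem[G]{G} S. Gelaki, Twisting of affine algebraic groups, III, arXiv:2610.29948.
\bibitem[KT]{KT} H. F. Kreimer, M. Takeuchi, Hopf algebras and Galois extensions of an algebra, Indiana Univ. Math. J. 30 (1981).
\bibitem[L]{L} G. Lusztig, Introduction to quantum groups, Birkh\"auser.
\bibitem[NT]{NT} S. Neshveyev, L. Tuset, Symmetric invariant cocycles on the duals of $q$-deformations, Adv. Math. 227 (2011).
\bibitem[Se]{Se} P. \v{S}evera, Quantization of Lie bialgebras revisited, arXiv:1401.6164.
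\bibitem[Sh]{Sh} B. Shoikhet, Koszul duality in deformation quantization and Tamarkin's approach to Kontsevich formality, arXiv:0805.0174.
\bibitem[T]{T} D. Tamarkin, Quantization of Lie bialgebras via the formality of the operad of little disks, Geom. Funct. Anal. 17 (2007).
\end{thebibliography}

\end{document}
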